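\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Kb}{\overline{K}}
\newcommand{\Kh}{\widehat{K}}

\begin{document}
\title{Terminal Fano varieties over $k(t)$ without rational points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of finding rational points on Fano varieties over the $C_1$ field $k(t)$, for $k$ algebraically closed of characteristic $p$. For every prime $p$ we construct regular Fano varieties which are geometrically terminal, have Picard number one, and have no point over $k((t))$. They are the generic fibres of Mori fibre spaces over $\PP^1_k$ with smooth total space and without sections. The case of a smooth generic fibre is left open.
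\end{abstract}

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $p>0$, and put $K=k(t)$ and $\Kh=k((t))$. By the theorems of Tsen and Lang \cite{La}, both fields are $C_1$: a hypersurface of degree at most $n$ in $\PP^n$ has a rational point. The conjecture attributed to Lang and Manin extends this statement to Fano varieties (see \cite{Es} and \cite{Ko96} IV.6). Esnault \cite{Es} proved it for smooth Fano varieties over finite fields. Over the function field of a curve, Graber, Harris and Starr \cite{GHS} and de Jong and Starr \cite{dJS} found a rational point on every smooth proper separably rationally connected variety. In characteristic zero this covers all Fano varieties with klt singularities, since they are rationally connected (\cite{Zh}, \cite{HM}). In particular, a complex Mori fibre space over a curve has a section.

In characteristic $p$ this argument is not available. Mildly singular Fano varieties need not be separably rationally connected \cite{Ko95}. Moreover, the generic fibre of a morphism between smooth varieties is regular, but it need not be smooth. The best result that we know for such fibres is due to Bernasconi and Tanaka \cite{BT}, in dimension two. A surface of del Pezzo type with field of constants a $C_1$ field $F$ has a point over $F$ if $p\geq 7$, over $F^{1/p}$ if $p=3,5$, and over $F^{1/4}$ if $p=2$.

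One is thus led to ask whether every regular Fano variety over $K$ has a rational point, at least when it remains terminal over the algebraic closure $\Kb$. In particular, does a Mori fibre space over $\PP^1_k$ with smooth total space have a section? In section \ref{sec:main} we show that both answers are negative, in every positive characteristic. Let $q>1$ be a power of $p$ and let $r\geq q+3$ be an integer.

\begin{thm}\label{thm:A}
There is a regular Fano variety $X/K$ with the following properties.
\begin{enumerate}
\item The variety $X_{\Kb}$ is locally factorial and terminal, it has Picard number one, and its singular locus has codimension $r$.
\item The degree of every closed point of $X_{\Kh}$ is divisible by $q$, whereas $X(K^{1/q})\neq\emptyset$. In particular $X(K)=X(\Kh)=\emptyset$, and $X$ has no zero-cycle of degree one.
\end{enumerate}
\end{thm}

The obstruction is a multiple fibre in a smooth model, and this model is itself a Fano variety.

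\begin{thm}\label{thm:B}
One can take for $X$ the generic fibre of a Mori fibre space $f:\X\to\PP^1_k$, where $\X$ is a smooth Fano variety over $k$ and each of the fibres over $0$ and $\infty$ is $q$ times a smooth divisor.
\end{thm}

We divide $\PP^{N-1}\times\PP^1$ by an infinitesimal equivalence relation whose degree does not depend on $N$, and we cut out $\X$ by equations whose number and degrees do not depend on $N$ either. For large $N$ the anticanonical class is then ample. Several ingredients are classical. Avoiding the singularities of a quotient by a complete intersection is the method of Godeaux and Serre \cite{Se}. The canonical class of an inseparable quotient was computed by Rudakov and Shafarevich \cite{RS}, and its torsion divisor classes by Samuel \cite{Sa}. Inseparable quotients were used by Hirokado \cite{Hi} to construct a non-liftable Calabi--Yau threefold, and by Maddock \cite{Ma} to construct regular del Pezzo surfaces with irregularity. Other pathological Mori fibre spaces, in characteristics $2$ and $3$, are due to Tanaka \cite{Ta}.\\

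\noindent\textbf{Remarks:}
\begin{enumerate}
\item The variety $X$ is \emph{not} smooth over $K$, although its non-smooth locus has arbitrarily large codimension. We do not decide whether smooth Fano varieties over $K$ have rational points, and we say nothing about the conjecture for smooth separably rationally connected varieties over arbitrary $C_1$ fields.
\item Let $C/k$ be any smooth connected curve, and let $t\in k(C)$ be a uniformizer at some point. Then $k(C)/K$ is separable and $k(C)\subset\Kh$. So $X_{k(C)}$ is again a regular Fano variety without rational points.
\item Since $q$ is arbitrary, the theorem of Bernasconi and Tanaka has no analogue in which the inseparable extension is independent of the dimension.
\end{enumerate}

\section{Background}

\noindent\textbf{Notations.} A variety over a field is a geometrically integral separated scheme of finite type. We write $K_Y$ for the canonical class of $Y$. A property holds for a \textsl{general} element of a $k$-vector space if it holds on a dense Zariski open subset. A set of negative dimension is empty.\\

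1. \textit{Fano varieties and their singularities.} All the Fano varieties that we meet are local complete intersections, so the following definitions suffice.

\begin{defi}
A \textsl{Fano variety} is a normal projective Gorenstein variety $Y$ with $-K_Y$ ample. A normal Gorenstein variety $Y$ is \textsl{terminal} if, for every birational morphism $Y'\to Y$ with $Y'$ normal, each exceptional prime divisor has positive coefficient in $K_{Y'/Y}$. A morphism $f:\X\to\PP^1_k$ from a smooth projective variety of dimension at least $2$ is a \textsl{Mori fibre space} if $f_*\OO_{\X}=\OO_{\PP^1}$, the class $-K_{\X}$ is $f$-ample, and the relative Picard number is one.
\end{defi}

The \textsl{Jacobian ideal} of a hypersurface $Y$ in a smooth variety is the ideal of $\OO_Y$ generated by the partial derivatives of a local equation.

\begin{lem}\label{lem:terminal}
Let $M$ be a smooth variety over an algebraically closed field and let $Y\subset M$ be a connected effective Cartier divisor. Assume that near each singular point of $Y$ the Jacobian ideal is $(x_1^q,\dots,x_r^q)$, where $x_1,\dots,x_r$ are functions on $M$ with independent differentials and $r\geq q+3\geq 5$. Then $Y$ is integral, locally factorial and terminal.
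\end{lem}

\begin{proof}
The singular locus has codimension at least $r-1\geq 4$ in $Y$. Hence $Y$ is normal, thus integral, and it is locally factorial by \cite{SGA2} XI 3.14.

Let $E$ be an exceptional prime divisor over $Y$, with valuation $v_E$ and uniformizer $\varpi$. Smooth varieties are terminal, so we may assume that the centre of $E$ lies in the singular locus. Complete $x_1,\dots,x_r$ to \'etale coordinates $x_1,\dots,x_n$ on $M$, and let $\Psi$ be a local equation of $Y$. Put $\mu=\min_{i\leq r}v_E(x_i)\geq 1$. By hypothesis there is an index $j$ with $v_E(\partial\Psi/\partial x_j)=q\mu$. The dualizing sheaf of $Y$ is generated by the residue
\[
\sigma=\Big(\frac{\partial\Psi}{\partial x_j}\Big)^{-1}\bigwedge_{i\neq j}dx_i .
\]
For $i\leq r$ write $x_i=\varpi^{\mu}g_i$, so that $dx_i=\varpi^{\mu}(dg_i+\mu g_i\,d\varpi/\varpi)$. The exterior product contains at least $r-1$ of these forms, and $d\varpi/\varpi$ occurs at most once in each term of its expansion. So $\sigma$ vanishes along $E$ to order at least
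\[
(r-1)\mu-1-q\mu\geq 2\mu-1>0. \qedhere
\]
\end{proof}

2. \textit{Complete intersections.} We will use three standard facts. For the second see \cite{SGA2} XII 3.7; the third is Tsen's theorem for systems of forms (see \cite{La}).

\begin{prop}\label{prop:ci}
Let $Y\subset\PP^{N-1}_F$ be the subscheme defined by $m$ forms of positive degrees $d_1,\dots,d_m$ over a field $F$.
\begin{enumerate}
\item If $m\leq N-2$, then $Y$ is non-empty and geometrically connected.
\item If $\dim Y=N-1-m\geq 3$, then $\Pic Y$ is generated by $\OO(1)$. Here $Y$ need not be smooth or reduced.
\item If $F\simeq k(t)$ and $d_1+\dots+d_m<N$, then $Y(F)\neq\emptyset$.
\end{enumerate}
\end{prop}

\begin{defi}
Let $\HH$ be a line bundle on a smooth $k$-variety $M$. A finite dimensional space $V$ of sections of $\HH$ \textsl{generates $1$-jets} if $V\to\HH/\mathfrak{m}_x^2\HH$ is surjective for every closed point $x$.
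\end{defi}

This property passes to smooth subvarieties. It gives the following form of Bertini's theorem, valid in all characteristics.

\begin{lem}\label{lem:bertini}
Assume that $V$ generates $1$-jets, and put $n=\dim M$. Let $T\subset M$ be locally closed, let $\mathcal{E}\subset\Omega_M|_T$ be a subbundle of rank $\epsilon$, and let $1\leq m\leq n-\epsilon$. For general $(s_1,\dots,s_m)\in V^m$, the set of points of $T$ at which all the $s_j$ vanish and the $ds_j$ are linearly dependent modulo $\mathcal{E}$ has dimension at most $\dim T+\epsilon-n-1$.
\end{lem}

\begin{proof}
Fix a closed point $x\in T$. The vanishing of the $s_j$ at $x$ imposes $m$ conditions. Their differentials modulo $\mathcal{E}_x$ then form an arbitrary $m\times(n-\epsilon)$ matrix, and the matrices of rank less than $m$ have codimension $n-\epsilon-m+1$. So the incidence set in $T\times V^m$ has dimension at most $\dim T+\dim V^m-(n-\epsilon+1)$. It remains to take a general fibre over $V^m$.
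\end{proof}

3. \textit{Multiple fibres.}

\begin{lem}\label{lem:index}
Let $f:\X\to\PP^1_k$ be proper with generic fibre $X$. Assume that $f^*(0)=qD$ for a Cartier divisor $D$. Then $q$ divides the degree of every closed point of $X_{\Kh}$.
\end{lem}

\begin{proof}
Let $F/\Kh$ be a finite extension, with normalized valuation $v_F$. A point of $X(F)$ extends to a morphism from the spectrum of the valuation ring of $F$ to $\X$. Near the image of the closed point, $t$ is a unit times a $q$-th power, so $q$ divides $v_F(t)$. As $\Kh$ is complete and $k$ is algebraically closed, $v_F(t)=[F:\Kh]$.
\end{proof}

\section{Main theorem}\label{sec:main}

\noindent\textbf{Notations.} Let $q>1$ be a power of $p$ and let $r\geq q+3$. Put $d=q(r+1)$ and choose an integer $N$ such that
\begin{equation}\label{eq:nu}
\nu:=N-(q-1)r-(2r+1)d>0 .
\end{equation}
Choose linear forms $\ell_1,\dots,\ell_N$ in $a=(a_1,\dots,a_r)$, any $r$ of which are linearly independent, with $\ell_i(a)=a_i$ for $i\leq r$. The infinitesimal group
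\[
G=\alpha_q^r=\Spec k[a_1,\dots,a_r]/(a_1^q,\dots,a_r^q)
\]
acts on $k[y_1,\dots,y_N,u,v]$, and on its fraction field, by
\begin{equation}\label{eq:action}
y_j\mapsto\frac{y_j}{1+\ell_j(a)y_j},\qquad u\mapsto u\prod_{i=1}^r(1+a_iy_i),\qquad v\mapsto v .
\end{equation}
This is indeed an action: it translates $z_j:=1/y_j$ by $\ell_j(a)$, and it fixes $uy_1\cdots y_r$ and $v$. Give $y_j$ the bidegree $(1,0)$ and $u,v$ the bidegree $(0,1)$. The formulas \eqref{eq:action} are homogeneous if $a_i$ has bidegree $(-1,0)$.

The $G$-invariant functions form a subsheaf of the structure sheaf of $\PP^{N-1}$, and likewise for $\PP^{N-1}\times\PP^1$. These subsheaves contain all $q$-th powers, and they are coherent over the sheaves of $q$-th powers. They therefore define projective varieties $\overline{W}$ and $\overline{P}$, together with finite universal homeomorphisms
\[
\pi:\PP^{N-1}\to\overline{W},\qquad \pi:\PP^{N-1}\times\PP^1\to\overline{P}.
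\]
We use $\pi$ to identify the underlying topological spaces. There is a projection $\overline{P}\to\overline{W}$, and the invariant function
\[
t=(u/v)^q
\]
defines a morphism $\overline{P}\to\PP^1_k$.

Let $V_0$ be the space of invariant forms of bidegree $(d,0)$, and $V_1$ the space of invariant forms of bidegree $((r+1)d,1)$. Let $\HH_0$ (on $\overline{W}$) and $\HH_1$ (on $\overline{P}$) be the sheaves of invariant sections of $\OO(d)$ and of $\OO((r+1)d,1)$.

For $J\subset\{1,\dots,N\}$ with $|J|=r+1$, the image of $(\ell_j)_{j\in J}:k^r\to k^J$ is a hyperplane. Let $U_J\subset\PP^{N-1}$ be the open set where $y_j\neq 0$ for all $j\in J$ and $(z_j)_{j\in J}$ lies outside this hyperplane. Put $U=\bigcup_JU_J$, and let $W\subset\overline{W}$ and $P\subset\overline{P}$ be the open subsets corresponding to $U$ and $U\times\PP^1$.

\begin{thm}\label{thm:main}
Let $s_1,\dots,s_r\in V_0$ be general, and then let $s_0\in V_1$ be general. The equations $s_0=\dots=s_r=0$ define a subscheme $\X\subset P$ which is closed in $\overline{P}$. Let $f:\X\to\PP^1_k$ be given by $t$, and let $X/K$ be its generic fibre.
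\begin{enumerate}
\item The scheme $\X$ is a smooth Fano variety of dimension $N-r-1$, and $f$ is a Mori fibre space. Each of its fibres over $0$ and $\infty$ is $q$ times a smooth divisor.
\item The scheme $X$ is a regular Fano variety. The variety $X_{\Kb}$ is locally factorial and terminal, it has Picard number one, and its singular locus has codimension $r$.
\item Every closed point of $X_{\Kh}$ has degree divisible by $q$, and $X(K^{1/q})\neq\emptyset$.
\end{enumerate}
\end{thm}

Theorems \ref{thm:A} and \ref{thm:B} follow at once.

\begin{proof}
Steps I to IV describe the quotients, Steps V and VI construct $\X$, and Steps VII to IX prove the three assertions.\\

\noindent\textbf{Step I:} \textsl{The complement $\Sigma$ of $U$ in $\PP^{N-1}$ has dimension at most $r-1$.}

\noindent Let $y\in k^N$ represent a point of $\Sigma$ and put $I=\{j:\;y_j\neq 0\}$. There is a vector $c\in k^r$ with $z_j=\ell_j(c)$ for all $j\in I$. This is clear if $|I|\leq r$. Otherwise, solve these equations for $r$ indices in $I$; the remaining ones hold because $y$ lies in no $U_J$. So the affine cone over $\Sigma$ is covered by finitely many images of open subsets of $\A^r$, one for each $I$.\\

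\noindent\textbf{Step II:} \textsl{The variety $W$ is smooth, and $P\to W$ is a $\PP^1$-bundle whose pull-back to $U$ is $U\times\PP^1$.}

\noindent Let $y^0\in k^N$ represent a point of $U_J$. By the definition of $U_J$, there are unique linear forms $\gamma=(\gamma_1,\dots,\gamma_r)$ and $w$ in the variables $(z_j)_{j\in J}$ such that
\[
z_j=\ell_j(\gamma)+w/y_j^0\qquad(j\in J).
\]
They have degree $-1$, and $\gamma(y^0)=0$, $w(y^0)=1$. By uniqueness, $G$ fixes $w$ and sends $\gamma$ to $\gamma+a$. For $1\leq i\leq r$ and $1\leq j\leq N$ put
\begin{equation}\label{eq:chart}
\beta_i=\frac{\gamma_i}{w},\qquad b_i=\beta_i^q,\qquad x_j=\frac{w}{z_j-\ell_j(\gamma)}=\frac{wy_j}{1-\ell_j(\gamma)y_j}.
\end{equation}
These functions have degree $0$ and are regular at $y^0$. The $b_i$ and $x_j$ are invariant, and $x_j$ is the constant $y_j^0$ if $j\in J$. Conversely,
\[
wy_j=\frac{x_j}{1+\ell_j(\beta)x_j}.
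\]
So the $N-1$ functions $\beta_1,\dots,\beta_r$ and $(x_j)_{j\notin J}$ identify a neighbourhood of $y^0$ with an open subset of $\A^{N-1}$. In these coordinates $G$ acts by $\beta\mapsto\beta+a/w$. Hence the invariant elements of $k(\beta,x)$ are exactly those of $k(b,x)$. Since affine space is normal, it follows that
\[
b_1,\dots,b_r,\qquad (x_j)_{j\notin J}
\]
identify a neighbourhood of $y^0$ in $W$ with an open subset of $\A^{N-1}$. We call it the \textsl{chart at $y^0$}, and shrink it when necessary. In particular $W$ is smooth and $\pi:U\to W$ is flat.

Next put $\theta=\prod_{i=1}^r(1-\gamma_iy_i)$, a function of degree $0$ with $\theta(y^0)=1$. The action \eqref{eq:action} divides $1-\gamma_iy_i$ by $1+a_iy_i$, so $u\theta$ is invariant. The same argument as above shows that $(u\theta:v)$ identifies $P$, over the chart at $y^0$, with the product of this chart and $\PP^1$. This proves the claim.

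We record the expression of $t$. Put $\xi=u\theta/v$. As $(1-\gamma_iy_i)^{-1}=1+\beta_ix_i$ for $i\leq r$, one has
\begin{equation}\label{eq:t}
t=\xi^q\prod_{i=1}^r(1+b_ix_i^q).
\end{equation}
Thus the divisor of $t$ on $P$ is $qD_0-qD_\infty$, where $D_0$ and $D_\infty$ are the sections of $P\to W$ given by $\xi=0$ and $\xi=\infty$. Moreover $dt/t$ is the pull-back of the form
\begin{equation}\label{eq:omega}
\omega=\sum_{i=1}^r\frac{x_i^q}{1+b_ix_i^q}\,db_i ,
\end{equation}
which is therefore independent of the chart and regular on $W$. The $db_i$ are independent, and $x_i$ vanishes exactly where $y_i$ does. So the zero set of $\omega$ is
\[
B=\{y_1=\dots=y_r=0\}\subset W ,
\]
which we endow with its reduced structure. If $y^0\in B$, then $J$ contains none of $1,\dots,r$, and $x_1,\dots,x_r$ are among the coordinates of the chart. Hence $B$ is smooth of codimension $r$, with ideal $(x_1,\dots,x_r)$ in that chart.\\

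\noindent\textbf{Step III:} \textsl{The sheaves $\HH_0$ and $\HH_1$ are invertible on $W$ and on $P$, with pull-backs $\OO(d)$ and $\OO((r+1)d,1)$. The spaces $V_0$ and $V_1$ generate their $1$-jets.}

\noindent The forms $y_j^d$ belong to $V_0$. They have no common zero on $\PP^{N-1}$, and they are local generators of $\HH_0$.

Consider the chart at $y^0$ and put $\Pi=\prod_{j\in J}y_j$. Then $\Pi\gamma_i$ and $\Pi w$ are forms of degree $r$. By \eqref{eq:chart}, each $\beta_i$ and each $x_j$ can be written as $A/A'$, where $A$ and $A'$ are forms of degree $r+1$ and $A'(y^0)\neq 0$. We then have respectively
\[
b_i=\frac{A^q}{A'^q},\qquad x_j=\frac{AA'^{q-1}}{A'^q}.
\]
In both cases the denominator and the quotient are invariant, hence so is the numerator. Thus every coordinate $\phi$ of the chart is $s/s'$, with $s,s'\in V_0$ and $s'(y^0)\neq0$. The section $s-\phi(y^0)s'$ vanishes at $y^0$, and its differential there is $s'\,d\phi$. So $V_0$ generates $1$-jets.

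As $\Pi^r\theta$ is a polynomial, $u\theta\,\Pi^{qr}$ and $v\,\Pi^{qr}$ are invariant forms of bidegree $(rd,1)$. Hence $\lambda\Pi^{qr}V_0\subset V_1$ for every linear combination $\lambda$ of $u\theta$ and $v$. Fix a closed point of $P$ above $y^0$. If $\lambda$ does not vanish at this point, these sections include a local generator of $\HH_1$, and they give all the cotangent directions coming from $W$. A non-zero $\lambda$ vanishing at the point gives the remaining direction.\\

\noindent\textbf{Step IV:} \textsl{The forms $db_1,\dots,db_r$ span a subbundle $\KK\subset\Omega_W$ independent of the chart, and $\pi^*K_W\simeq\OO_U(-N+(q-1)r)$.}

\noindent In a chart, the kernel of $\pi^*\Omega_W\to\Omega_U$ is free on the $db_i$, and its cokernel $\Omega_{U/W}$ is free on the $d\beta_i$. Denote the data of a second chart by primes. Since $\gamma_i-\gamma_i'$ is invariant, on the overlap one has
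\[
\beta_i=\frac{w'}{w}\,\beta_i'+\phi_i ,
\]
where $w'/w$ and $\phi_i=(\gamma_i-\gamma'_i)/w$ are functions on $W$. Consequently
\[
d\beta_i=\frac{w'}{w}\,d\beta_i'\ \text{ in }\Omega_{U/W},\qquad db_i=\Big(\frac{w'}{w}\Big)^q db_i'\ \text{ in }\Omega_W .
\]
So $\KK$ is well defined. As $w$ is a local generator of $\OO(-1)$, these relations also give $\Omega_{U/W}\simeq\OO_U(1)^{\oplus r}$ and $\pi^*\KK\simeq\OO_U(q)^{\oplus r}$. We obtain an exact sequence
\[
0\to\OO_U(q)^{\oplus r}\to\pi^*\Omega_W\to\Omega_U\to\OO_U(1)^{\oplus r}\to0 ,
\]
and the formula follows on taking determinants.\\

\noindent\textbf{Step V:} \textsl{The subscheme $Z=\{s_1=\dots=s_r=0\}$ of $\overline{W}$ lies in $W$. It is smooth of codimension $r$ and transversal to $B$. The map $\KK\to\Omega_Z$ is injective on the fibres at the points of $B\cap Z$. The form $\omega|_Z$ vanishes only on $B\cap Z$ and on a finite set $\Phi$.}

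\noindent The system $V_0$ has no base point on $\PP^{N-1}$. By Step I, $r$ general members have no common zero on $\Sigma$, so $Z\subset W$. Apply Lemma \ref{lem:bertini} on $W$, with $m=r$, to the following pairs $(T,\mathcal{E})$:
\[
(W,0),\qquad(B,\mathcal{N}^\vee_{B/W}),\qquad(B,\KK|_B),\qquad(W\setminus B,\ \OO\cdot\omega).
\]
Here $\mathcal{N}^\vee$ denotes the conormal bundle. The bounds given by the lemma are $-1$, $-1$, $-1$ and $0$. These are the four remaining claims.\\

\noindent\textbf{Step VI:} \textsl{The scheme $\X$ is smooth and projective of dimension $N-r-1$, and it is transversal to $D_0$ and $D_\infty$. The inverse image $B_{\X}$ of $B$ in $\X$ is smooth of codimension $r$, and the $db_i$ are independent in $\Omega_{\X}$ at its points. The morphism $f$ is smooth outside $D_0\cup D_\infty\cup B_{\X}$ and finitely many closed points.}

\noindent Let $M\subset P$ be the inverse image of $Z$. It is a $\PP^1$-bundle over $Z$, hence smooth of dimension $N-r$, and it is closed in $\overline{P}$. Let $B_M\subset M$ be the inverse image of $B\cap Z$. By Step V, it is smooth of codimension $r$, and $\KK$ gives a subbundle of rank $r$ of $\Omega_M|_{B_M}$. Let $M^\circ$ be the complement in $M$ of $D_0$, $D_\infty$, $B_M$ and the fibres above $\Phi$. The form $dt=t\,\omega$ has no zero on $M^\circ$.

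Now $\X$ is the divisor $s_0=0$ in $M$. Apply Lemma \ref{lem:bertini} on $M$, with $m=1$, to $(M,0)$, to $(B_M,\KK)$, and to each of $B_M$, $D_0\cap M$, $D_\infty\cap M$ with its conormal bundle. In all five cases the bound is $-1$, which gives the claims about smoothness, transversality and the $db_i$. For the pair $(M^\circ,\OO\cdot dt)$ the bound is $0$, so $f$ has finitely many critical points in $M^\circ$. Finally, a general $s_0$ does not vanish identically on any of the finitely many lines above $\Phi$, so $\X$ meets them in a finite set.\\

\noindent\textbf{Step VII:} \textsl{Proof of assertion 1.}

\noindent Let $\X'\subset\PP^{N-1}\times\PP^1$ be defined by $s_0=\dots=s_r=0$. The morphism $\pi:\X'\to\X$ is a finite universal homeomorphism. Each fibre of the second projection $\X'\to\PP^1$ is defined by $r+1$ forms in $\PP^{N-1}$. It is non-empty and geometrically connected by Proposition \ref{prop:ci}. So $f$ is surjective with geometrically connected fibres. Hence the smooth scheme $\X$ is integral, and $f$ is flat of relative dimension $N-r-2$. By \eqref{eq:t} and Step VI, its fibres over $0$ and $\infty$ are $q$ times the smooth divisors $D_0\cap\X$ and $D_\infty\cap\X$. Its generic fibre is Cohen--Macaulay and generically smooth, hence geometrically reduced. Therefore $f_*\OO_{\X}=\OO_{\PP^1}$.

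By Steps II and IV, one has $\pi^*K_P\simeq\OO(-N+(q-1)r,-2)$. Adjunction and \eqref{eq:nu} give
\[
\pi^*K_{\X}\simeq\OO_{\X'}\big(-N+(q-1)r+rd+(r+1)d,\ -2+1\big)=\OO_{\X'}(-\nu,-1).
\]
Since $\pi$ is finite and surjective, $-K_{\X}$ is ample.

The geometric fibre of $f$ over $t=\tau$ is the image, under a finite morphism, of the fibre of $\X'$ over $u/v=\tau^{1/q}$. The latter is a complete intersection of dimension $N-r-2\geq3$, so it has Picard number one by Proposition \ref{prop:ci}. Pull-back by a finite surjection is injective on numerical classes. Hence every geometric fibre of $f$ has Picard number one. A line bundle on $\X$ is thus numerically proportional to $K_{\X}$ on each fibre, and the ratio is constant because intersection numbers are constant in flat families. So the relative Picard number is one.\\

\noindent\textbf{Step VIII:} \textsl{Proof of assertion 2.}

\noindent The local rings of $X$ are local rings of $\X$, so $X$ is regular. Its canonical class is the restriction of $K_{\X}$, so $-K_X$ is ample.

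Let $\tau\in\Kb$ be the image of $t\in K$. Then $X_{\Kb}$ is the connected hypersurface $t-\tau=0$ in the smooth variety $\X\times_k\Kb$. Its Jacobian ideal is generated by the coefficients of $dt=t\,\omega$. By Step VI, it is smooth away from $B_{\X}$. Near $B_{\X}$ we use the charts centred at points of $B$. There the $db_i$ are part of a basis of $\Omega_{\X}$, so \eqref{eq:omega} shows that the Jacobian ideal is
\[
(x_1^q,\dots,x_r^q).
\]
The functions $x_1,\dots,x_r$ define the smooth subscheme $B_{\X}$ of codimension $r$, so their differentials on $\X$ are independent. By Lemma \ref{lem:terminal}, $X_{\Kb}$ is integral, locally factorial and terminal. Its Picard number was found in Step VII.

The singular locus of $X_{\Kb}$ is the geometric generic fibre of $B_{\X}\to\PP^1_k$. It is homeomorphic to the zero set of $2r+1<N$ forms in $\PP^{N-1}$, so it is non-empty. It therefore has codimension $r$.\\

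\noindent\textbf{Step IX:} \textsl{Proof of assertion 3.}

\noindent The divisibility follows from assertion 1 and Lemma \ref{lem:index}. Substituting $(u,v)=(t^{1/q},1)$ in $s_0,\dots,s_r$ gives forms in $N$ variables over $K^{1/q}=k(t^{1/q})$ whose degrees add up to $(2r+1)d<N$. By Proposition \ref{prop:ci} they have a non-trivial common zero. Its image under $\pi$ is a point of $X(K^{1/q})$.
\end{proof}

\noindent\textbf{Example:} Take $p=q=2$ and $r=5$. Then $d=12$, and \eqref{eq:nu} holds for $N=138$. The variety $\X$ is cut out in a quotient of $\PP^{137}\times\PP^1$ by five equations of bidegree $(12,0)$ and one of bidegree $(72,1)$. It is a smooth Fano variety of dimension $132$ with a Mori fibration over $\PP^1_k$ having two double fibres. We have not tried to minimize the dimension.\\

\noindent\textbf{Remarks:}
\begin{enumerate}
\item The construction cannot give a smooth generic fibre. The non-smooth locus is defined by the $r$ equations $y_1=\dots=y_r=0$, whereas the Fano condition \eqref{eq:nu} forces $\dim X$ to be much larger than $r$.
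\item Nor can one remove this locus by a modification over $K$. On a smooth $K$-variety $Y$ the form $dt\in\Omega_{Y/k}$ vanishes nowhere, while on $X$ it vanishes at the non-smooth points. So every $K$-morphism $Y\to X$ misses these points.
\end{enumerate}

\end{document}
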